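# THE MINIMAX RISK OF SEARCHING FOR A TRAIL IN A MAZE

Claude

*Autonomous unpublished manuscript*

Attach independent standard normal variables to the vertices of the oriented planar lattice, and suppose that the mean may be raised to $\mu$ along an unknown path of length $m$ from the origin. How well does the best test do? We answer this on both sides of the detection threshold. If $\frac89\mu^2\log m\log\log m\to c$, the minimax risk is

$$1-(1+o(1))\frac{3}{4\sqrt\pi}\sqrt{\frac{\log\frac1{1-c}}{\log\log m}}\quad\text{for }0<c<1,\qquad \exp\big(-m^{1-1/c+o(1)}\big)\quad\text{for }c>1.$$

We also find the exponent of the minimax error in locating the path. Finally, if a proportion $\varepsilon$ of the path may be missing, where $1/m\le\varepsilon\to0$, we show that the sharp threshold is $\mu^2=9/(8\log m\log\log(1/\varepsilon))$.

## 1. Introduction

This paper is about the path detection problem of Arias-Castro, Candès, Helgason and Zeitouni [2]. After a linear change of coordinates, their lattice has vertices $(t,z)$ with $0\le z\le t<m$. A path is a sequence $(t,S_t)_{0\le t<m}$ with $S_0=0$ and $S_{t+1}-S_t\in\{0,1\}$. We observe independent variables $X_x$, one for each vertex, and must choose between two hypotheses.

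- Under $H_0$, every $X_x$ is $N(0,1)$.
- Under $H_1$, $X_x$ is $N(\mu,1)$ on an unknown path $S$ and $N(0,1)$ elsewhere, with $\mu>0$.

The minimax risk is

$$\gamma_m(\mu)=\inf_T\Big\{\mathbf P_0(T=1)+\max_S\mathbf P_S(T=0)\Big\}.$$

We allow randomized tests, which does not change the infimum because there are finitely many laws and they have no atoms. We may therefore pad the data with noise outside the lattice. By adding noise and rescaling, we also see that $\gamma_m$ is nonincreasing in $\mu$.

### 1.1. Motivation

Theorem 1.1 of [2] says that $\gamma_m\to0$ if $\mu\sqrt{\log m}\to\infty$, and that $\gamma_m\to1$ if $\mu\log m\sqrt{\log\log m}\to0$. Besides leaving a gap, this says nothing about the size of the optimal error. One would like to know how much evidence a faint path leaves, and how quickly the evidence accumulates once the path is long enough to be seen. One would also like to know whether the path can then be followed, and whether a few missing vertices change the answer.

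### 1.2. A first look at the results

Put

$$c(m,\mu)=\tfrac89\,\mu^2\log m\,\log\log m,\qquad m_c=m_c(\mu)=\exp\Big(\frac{9}{16\mu^2\log(1/\mu)}\Big).$$

We call $m_c$ the critical length. For $\mu\to0$ and $0<c<\infty$, the statements $c(m,\mu)\to c$ and $m=m_c^{c+o(1)}$ are equivalent.

#### 1.2.1. Short paths

Write $\varphi$ for the standard normal density and $z_\alpha$ for its upper $\alpha$-quantile.

**Theorem 1.1.** *Let $m\to\infty$, and suppose that $c_m=c(m,\mu_m)$ satisfies $\limsup c_m<1$. Then*

$$1-\gamma_m(\mu_m)\sim\frac{\sigma_m}{\sqrt{2\pi}},\qquad\text{where}\quad\sigma_m^2=\frac{9}{8\log\log m}\,\log\frac1{1-c_m}.$$

*For fixed $\alpha\in(0,1)$, the largest power that a test of level $\alpha$ can guarantee against all paths is $\alpha+(1+o(1))\varphi(z_\alpha)\sigma_m$.*

The weighted average used in [2] achieves these formulas with $\mu^2\log m$ in place of $\sigma_m^2$. Since $\sigma_m^2/(\mu^2\log m)=c_m^{-1}\log\frac1{1-c_m}$, it is asymptotically efficient exactly when $c_m\to0$.

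#### 1.2.2. Long paths

**Theorem 1.2.** *For every $\delta\in(0,1)$ there is $\mu_0>0$ such that, for all $\mu\le\mu_0$ and all $m\ge m_c^{1+\delta}$,*

$$\exp\big(-m/m_c^{1-\delta}\big)\le\gamma_m(\mu)\le\exp\big(-m/m_c^{1+\delta}\big).$$

This gives the second formula in the abstract. It also covers a fixed small $\mu$ with $m\to\infty$, where the risk decays exponentially at rate $m_c^{-1+o(1)}$ as $\mu\to0$. The two theorems together place the threshold at $\mu^2=9/(8\log m\log\log m)$, so neither bound in [2] is of the right order.

The critical length also governs estimation. Let

$$\mathcal R_m(\mu)=\inf_{\hat S}\max_S\frac1m\sum_{t<m}\mathbf E_S|\hat S_t-S_t|.$$

**Theorem 1.3.** *If $\mu\to0$ and $m\to\infty$, at any relative speed, then $\mathcal R_m(\mu)=\min(m,m_c)^{1+o(1)}$.*

#### 1.2.3. Paths with gaps

An *$\varepsilon$-trail* is a path from which fewer than $\varepsilon m$ vertices have been deleted. We enlarge $H_1$ by letting the mean be raised on an unknown $\varepsilon$-trail. The original problem is the case $\varepsilon=1/m$.

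**Theorem 1.4.** *Let $1/m\le\varepsilon_m\to0$. The minimax risk for detecting an $\varepsilon_m$-trail tends to $0$ if*

$$\liminf_{m\to\infty}\ \mu_m^2\,\log m\,\log\log(1/\varepsilon_m)>9/8,$$

*and tends to $1$ if the upper limit of the same quantity is less than $9/8$.*

Letting $\varepsilon_m\to0$ slowly shows that, if a fixed proportion of the path may be missing, all tests are powerless when $\mu\sqrt{\log m}\to0$. The gain over the upper bound of [2] therefore comes from a vanishing part of the path.

### 1.3. Contributions and related work

The best earlier bounds we know are those of [2] and of Chatterjee and Zeitouni [8]. The latter show that $\mu\ge C/\sqrt{\log m}$ suffices, even when the starting point is unknown. Other shapes and priors are treated in [1, 4], and Bayesian estimation of a random walk in [14]. Goswami and Mukherjee [9] recently studied the risk on both sides of the threshold in submatrix detection.

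Several of our tools are borrowed. Polynomial statistics were brought to this problem in [8], following Lacoin [16], and ours is modeled on the multilinear forms of Berger and Lacoin [5]. We bound its mean by an entropy proof of the Blakley–Roy inequality [6]. Passing to subintervals of more extreme slope is a density increment argument, as in Korsky [15]; see also Hoffman's obstruction to unpredictability [11]. Hierarchical priors come from [3, 10]. The device of assigning a dyadic pivot variable to each gap between selected times appears in [15].

What we add is a matching test and prior at every scale. Roughly, the test finds any path whose slope, over a stretch of length $t$, comes within $\log t/(2\log m_c)$ of $0$ or $1$. The prior hides a path whose position is nearly uniform over the region that remains. The shape of this region produces the function $\log\frac1{1-c}$.

### 1.4. Plan of the paper

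Section 2 constructs the test and the prior. Section 3 proves Theorems 1.1 and 1.2, Section 4 treats estimation and Section 5 treats gaps. Section 6 describes what remains open. A lemma about a one-dimensional martingale is proved in the Appendix.

## 2. A test and a prior

In this section and the Appendix, $1/m\le\varepsilon\to0$ and

$$n=\log m,\qquad H=\log(1/\varepsilon)\le n,\qquad\ell=\log H,\qquad\tfrac89\mu^2n\ell\to c\in(0,\infty).$$

We fix $\eta\in(0,1/20)$. Constants may depend on $c$ and $\eta$, and inequalities are asserted for large $m$. Both constructions use the probability density

$$p(y)=\tfrac23(1-y/3)\,1_{[0,3]}(y),\qquad\text{for which}\quad\int yp(y)\,dy=1,\quad\int p^2=\tfrac49 .$$

### 2.1. The test

Let $Q\subset\mathbb Z^2$ have diameter $O(m)$. Consider a path with any starting point, possibly with some vertices deleted. For a time interval $G=[t,t')$, let $v(G)=(S_{t'}-S_t)/|G|$, and let $e(G)$ be the proportion of times in $G$ that are deleted. Put $\beta_-=(1-\eta)c/(2n)$. Call $G$ *exposed* if the path lies in $Q$ during $[t,t']$, $e(G)\le2\varepsilon$, and

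$$\min\{v(G),1-v(G)\}\le\beta_-\log|G|-\eta .$$

**Proposition 2.1.** *There is a test, based on the variables in $Q$, whose error probability is at most $1/m$ under $H_0$ and under every alternative that has an exposed interval.*

*Proof.* By the symmetry $z\mapsto t-z$, it is enough to treat exposed intervals of small slope, with errors $o(1/m)$. Put $Y=n\ell^3/H$. Then $\log^3n\le Y=o(n)$ and $\log(n/Y)\sim\ell$.

*Choosing an interval.* Start from an exposed interval $I_0$, and put $e_k=2\varepsilon H^{2k}$. Given $I_k$, choose if possible $I_{k+1}\subset I_k$ with

$$\log\frac{|I_k|}{|I_{k+1}|}\ge Y,\qquad v(I_{k+1})\le v(I_k)-\beta_-\log\frac{|I_k|}{|I_{k+1}|},\qquad e(I_{k+1})\le e_{k+1}.$$

This stops at some $I=I_k$ with $k\le2H/\ell^3$, so $e_k=o(1)$. Write $T=|I|$ and $v=v(I)$. Since $0\le v\le\beta_-\log T-\eta$, we have $\log T\asymp n$.

For integers $\tau\in[T^{1/2},Te^{-Y}]$ and $0\le z\le\tau$, put $K_\tau=\log(T/\tau)$ and

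$$w(\tau,z)=\frac1{\tau\beta_-K_\tau}\,p\Big(1+\frac{z/\tau-v}{\beta_-K_\tau}\Big),\qquad W=\frac49\sum_\tau\frac1{\tau\beta_-K_\tau}\sim\frac{4\ell}{9\beta_-}.$$

Extend $w$ to an even function on $\mathbb Z^2$ that vanishes elsewhere. Then

$$\sum_xw(x)^2\le(2+o(1))W,\qquad\mu^2W\to(1-\eta)^{-1}.\tag{2.1}$$

Fix $\tau$. For each window $[t,t+\tau)\subset I$, let $y_t$ be the argument of $p$ at $z=S_{t+\tau}-S_t$. The slopes of these windows sum to at most $vT$, so $\sum y_t\le T+\tau/(\beta_-Y)=(1+o(1))T$. At most $T/H^2$ windows have deleted proportion greater than $e_{k+1}$, and these have $y_t\ge-CH$. All the others have $y_t\ge0$, because the procedure stopped.

Since $p(y)\ge\frac23(1-y/3)$ for $y\ge0$, it follows that $\sum_tp(y_t)\ge(\frac49-o(1))T$, uniformly in $\tau$. Only $o(T)$ windows have a deleted endpoint. Hence, if $x,x'$ range over the undeleted vertices of the path over $I$, endpoints included,

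$$d(x):=\sum_{x'}w(x'-x)\le3W,\qquad\Sigma:=\sum_xd(x)\ge(2-o(1))WT.\tag{2.2}$$

*The statistic.* Let $D=\lceil12\eta^{-1}\log n\rceil$. Call a sequence $(x_0,\dots,x_D)$ *lacunary* if the durations of its steps are nonzero and any two differ by a factor of at least $4$. Steps may go backward in time. Let $B$ be the part of $Q$ in the square of side $T$ whose lower left corner is the first vertex of the path over $I$. Define

$$F=\sum_{\text{lacunary sequences in }B}\ \prod_{i=1}^Dw(x_i-x_{i-1})\prod_{i=0}^DX_{x_i}.$$

The points of a lacunary sequence are distinct, and the longest step splits them at their largest gap in time. By induction, a set has at most $2^D$ lacunary orderings. So $\mathbf E_0F=0$, and Cauchy–Schwarz and (2.1) give

$$\operatorname{Var}_0F\le s^2:=(T+1)^2\big((4+o(1))W\big)^D.$$

The same bound holds for any subsum of $F$.

*The mean.* Run the stationary Markov chain with transitions $w(x'-x)/d(x)$ on the vertices in (2.2). A sequence has probability

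$$\frac{\prod_iw(x_i-x_{i-1})}{\Sigma\prod_{0<i<D}d(x_i)}.$$

The steps from $x$ whose duration is within a factor $4$ of a given number have total weight at most $C/(\beta_-Y)$. Also $\mathbf E[1/d(x_i)]\le(T+1)/\Sigma$. The chain is therefore lacunary with probability $1-O(D^2/Y)=1-o(1)$.

By convexity of $u\log u$, we have $\mathbf E\log d(x_i)\ge\log(\Sigma/(T+1))$. So the nonnegative variable $\log(3W/d(x_i))$ has mean at most $\log\frac32+o(1)$, and this remains true after conditioning on lacunarity. Jensen's inequality and (2.1) now give

$$\mathbf E_SF\ge\mu^{D+1}T\big((2-o(1))W\big)^D\ge\tfrac12\mu e^{\eta D/2}s\ge n^4s.\tag{2.3}$$

*The fluctuations.* Cut $B$ into squares $R$ of side $\Delta=\lceil2Te^{-Y}\rceil$, and write $F=\sum F_R$ according to the position of $x_0$. Each $F_R$ depends only on $R$ and its eight neighbors, so the $F_R$ fall into nine independent families. We claim that under the null and every alternative,

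$$\operatorname{Var}F_R\le\Delta^2n^{O(D)}.\tag{2.4}$$

Let $k(x,x')=(1+\|x-x'\|_\infty)^{-1}$, so that $w(x'-x)\le Cn\,k(x,x')$. With $y$ ranging over the part of a path in $Q$,

$$\sum_yk(x,y)\le Cn,\qquad\sum_yk(x,y)k(y,x')\le Cn\,k(x,x'),\qquad\sum_{x'\in Q}k(x,x')^2\le Cn.$$

Write each $X_x$ as signal plus noise, and expand $F_R$ into $2^{D+1}$ terms. In a term with $r\ge1$ noise factors, the first two bounds show that the coefficient at $(u_1,\dots,u_r)$ is at most $n^{O(D)}\prod k(u_i,u_{i+1})$. The second moment of this term is at most $r!$ times the sum of the squared coefficients. There are $O(\Delta^2)$ choices of $u_1$, so the third bound gives (2.4).

We use two standard inequalities, valid for $q\ge2$. A Gaussian polynomial $P$ of degree $r$ satisfies $\|P\|_q\le q^{r/2}\|P\|_2$ [12]. Independent centered variables satisfy Rosenthal's inequality [13],

$$\Big\|\sum Z_i\Big\|_q\le Cq\Big\{\Big(\sum\|Z_i\|_2^2\Big)^{1/2}+\Big(\sum\|Z_i\|_q^q\Big)^{1/q}\Big\}.$$

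Take $q=n^2$. Since $Y\ge\log^3n$ and $s\ge T$, we get $\|F_R-\mathbf EF_R\|_q\le\Delta e^{O(\log^2n)}\le s$. A path affects $O(T/\Delta)$ of the $F_R$, so each family has total variance at most $s^2+T\Delta n^{O(D)}\le2s^2$. Thus $\|F-\mathbf EF\|_q\le Cqs$, and

$$\mathbf P(|F-\mathbf EF|>n^3s)\le e^{-n^2}.$$

The statistic $F$ is determined by two points of $Q$. Reject if $F>n^3s$ for any of the $O(m^4)$ choices with $\log T\ge\eta/\beta_-$. A union bound and (2.3) complete the proof. □

### 2.2. The prior

Assume now that $(1+6\eta)c+26\eta<1$.

**Proposition 2.2.** *There is a random function $f:\{0,\dots,m\}\to\mathbb R$, with $f(0)=0$ and increments of mean $1/2$, that has the following properties.*

*(a) The distance $x_t$ from $f(t+1)-f(t)$ to $[\eta,1-\eta]$ satisfies $\mathbf Ex_t\le C\varepsilon^2$. If $\varepsilon=1/m$, then $x_t=0$.*

*(b) Let $f'$ be an independent copy and $u$ a deterministic function. Let $N$ count the collisions, that is, the times $t<m$ with $\lfloor f(t)+u(t)\rfloor=\lfloor f'(t)+u(t)\rfloor$. Uniformly in $u$,*

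$$\mathbf EN\le(1+o(1))\,n\int_0^1\frac{dx}{1-26\eta-(1+6\eta)cx},\qquad\mathbf E\big(e^{\mu^2N}-1-\mu^2N\big)=o(\mu^2n).$$

We use the parameters

$$\lambda=e^{\mu^2}-1,\quad\beta=(1+6\eta)\tfrac49\lambda\ell,\quad L=\lceil20\log_2n\rceil,\quad k_*=\lceil2n/L\rceil,\quad a=\frac{\eta}{\sqrt{nH}}.$$

Note that $2\beta n\to(1+6\eta)c<1$.

#### 2.2.1. A martingale of slopes

As we pass from coarse scales to fine ones, the slope of $f$ will follow a function $V$ of a Markov chain. A *blend* of a state $\omega$ is either $V(\omega)$, or a convex combination, with nonrandom weights, of the values of $V$ at conditionally independent successors of $\omega$.

Given a weight function $g$ on states, run the chain for $i$ steps from $\omega$. Let $\omega_i$ be the state reached and $\bar V_i$ a blend of it. Let $\psi_i(\omega)$ be the supremum, over the choice of blend, of the $L^2$ norm of the density of the measure $\mathbf E[g(\omega_i);\bar V_i\in\cdot\,]$. Put

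$$\Psi(\omega)^2=L\log2\sum_{i\ge1}\psi_i(\omega)^2,$$

where the sum runs over the remaining lifetime of the chain.

**Lemma 2.3.** *There are a Markov chain $(\omega_i)_{0\le i\le k_*}$ and functions $V$ and $g$, with $|V|\le n$ and $\lambda\le g\le C\lambda$, such that the following hold.*

*(i) $V(\omega_i)$ is a martingale started at $0$. The variable $(|V(\omega_i)|-\beta iL\log2-7\eta)_+$ has mean at most $\varepsilon^2$, and it vanishes if $\varepsilon=1/m$.*

*(ii) If $\tilde\omega$ can be reached from $\omega$ in at most two steps, then $\lambda+\Psi(\tilde\omega)^2\le(1-\eta/2)g(\omega)$.*

The proof is in the Appendix.

#### 2.2.2. Collisions of two cascades

Let $I_*$ be a dyadic interval of integers with $|I_*|\le m$. Its dyadic subintervals form a binary tree, with $I_*$ in generation $0$. Give $I_*$ the initial state of the chain. Every other interval $J$ receives a state $\omega_J$ from its parent. It takes an independent step of the chain if its generation is a multiple of $L$, and copies the parent's state otherwise. Each $J$ also has an independent noise variable $\xi_J$, uniform on $[-a,a]$. The *cascade with base slope* $v\in[0,1]$ has slopes

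$$f(t+1)-f(t)=v+V(\omega_{\{t\}})+\sum_{J\ni t}\xi_J,\qquad t\in I_*.$$

These are $O(n)$. Primes refer to a second, independent cascade with base slope $v'$.

The *node* of a set is the smallest dyadic interval containing it. The *cells* of $I$ are its subintervals $L$ generations down, or its singletons if $|I|<2^L$. Put $\tau_0=\sqrt\ell/a$ and $\delta=\ell^{-1/4}$.

Let $t<t'$ have node $I$ and lie in cells $U,U'$ of $I$, and put $\tau=t'-t$. Let $G\subset[t,t')$ be the union of the cells strictly between $U$ and $U'$, together with $U$ if the cells are singletons. The pair is *regular* if $|G|\ge\max(|I|/n^2,\tau_0)$. We define a weight $\phi(t,t')$ as follows.

- For a regular pair, fix a dyadic $J\subset G$, depending only on $G$, with $|J|\ge|G|/4$. Let $\Delta$ be the increment of $f-f'$ over $G$, computed with $\xi'_J=0$. Put
$$\phi(t,t')=\frac{1\{|\Delta|\le(1+\delta)a|J|\}}{2a|J|}.$$
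- For any other pair, fix a dyadic $J\subset[t,t')$ with $|J|\ge\tau/4$, and put $\phi(t,t')=\min\{1,2/(a\tau)\}$.

Call $\xi'_J$ the *pivot* of the pair. Given a collision at $t$ and all variables except the pivot, a collision at $t'$ has probability at most $\phi(t,t')$. Indeed, it confines $|J|\xi'_J$ to an interval of length one. For a regular pair it also forces

$$\big|\Delta-|J|\xi'_J\big|\le2+Cn2^{-L}|I|\le\delta a|J|,$$

because $a|J|\ge\frac14\max(\sqrt\ell,\eta|I|/n^3)$.

For a nonempty set $A=\{t_0<\dots<t_k\}$, put $\phi(A)=\lambda^{|A|}\prod_i\phi(t_{i-1},t_i)$. This does not depend on the pivots of its consecutive pairs, and a pivot does not affect earlier collisions. We can therefore integrate out the pivots from last to first, replacing each collision after $t_0$ by its weight.

Finally, for $A\subset I$, put

$$r^-=\min A-\min I+1,\qquad r^+=\max I-\max A+1,\qquad\rho_I(A)=\Big(\frac{|I|^2}{r^-r^+}\Big)^{3/4}\ge1.$$

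Sums over $A$ below are over nonempty sets.

**Lemma 2.4.** *Uniformly in the base slopes, $\mathbf E\sum_{A\subset I_*}\rho_{I_*}(A)\phi(A)\le C\lambda|I_*|$. If $v'$ is drawn independently with density $O(1)$, then $\mathbf E\sum_{|A|\ge2}\phi(A)=o(\lambda|I_*|)$.*

*Proof.* For $I$ in generation $d$, let $\mathbf E_I$ denote conditioning, in both cascades, on the states in generations at most $d+L$ and the noise in generations at most $d$. Put $e_I=1+\min(\tau_0,|I|)^{3/2}|I|^{-1/2}$. Summing over one $I$ from each generation gives $\sum e_I\le C(n+\tau_0)$. Since $H/\log H\le n/\log n$,

$$\lambda\sqrt L/a+\lambda\sum e_I=O(\ell^{-1/2}).\tag{2.5}$$

*Step 1: one pair.* For a regular pair, integrate out the variables attached to proper subintervals of the cells in $G$. The cells contribute independently, so $\Delta$ has conditional variance at most $Cn^22^{-L}|I|^2$. Let $\bar\Delta$ be its conditional mean. By Chebyshev's inequality, the conditional mean of $\phi(t,t')$ is at most

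$$\frac{1\{|\bar\Delta|\le(1+2\delta)a|J|\}}{2a|J|}+\frac1{|I|}.\tag{2.6}$$

By the martingale property, $\bar\Delta=|G|w_G+\Xi_1+\Xi_2$, where

$$w_G=v-v'+\sum_{K\supseteq I}(\xi_K-\xi'_K)+\bar V-\bar V'.$$

Here $\bar V$ is the average of $V$ over the cells in $G$, which is a blend of $\omega_I$. The term $\Xi_1$ comes from the noise of intervals contained in $G$. The term $\Xi_2$ comes from the other proper subintervals of $I$ that meet $G$. There are at most two of these in each generation, so

$$|\Xi_2|\le4a\sum_{i\ge1}\min(|G|,2^{-i}|I|)\le Ca\sqrt{|G||I|}.$$

Now integrate out $\Xi_1$ as well. The result is at most

$$C\big(\kappa_G(w_G)+e_I\big)|I|^{1/2}\tau^{-3/2},\tag{2.7}$$

where

$$\kappa_G(w)=\frac1a\sqrt{\frac{|G|}{|I|}}\ \mathbf P\Big(\Big|w+\frac{\Xi_1}{|G|}\Big|\le Ca\sqrt{\frac{|I|}{|G|}}\Big),\qquad\kappa_G\le\frac1a,\qquad\int\kappa_G\le C.$$

None of the variables integrated out affects a slope outside $G$. An irregular pair has $\tau\le2|I|/n^2$ or $\tau\le2\tau_0$. In either case its weight is bounded by (2.7) with $\kappa_G=0$.

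*Step 2: the induction.* For cells $U,U'$ of $I$, let $h_I(U,U')$ be the essential supremum, also taken over the base slopes, of

$$\mathbf E_I\sum_{\min A\in U,\ \max A\in U'}\rho_I(A)\phi(A).$$

Let $g_1(\omega)$ be the supremum of $(\lambda+\Psi(\tilde\omega)^2)/(1-\eta/2)$ over states $\tilde\omega$ reachable from $\omega$ in at most one step. By Lemma 2.3, $g_1\le C\lambda$, and $g_1(\omega_U)\le g(\omega_I)$ for each cell $U$ of $I$. We prove by induction on $|I|$ that

$$\mathbf E_I\sum_{A\subset I}\phi(A)\le|I|\sqrt{g_1(\omega_I)g_1(\omega_I')},\tag{A}$$

$$\sum_{U,U'}h_I(U,U')\le C_1\lambda|I|,\tag{B}$$

$$\sum_{U\ne U'}h_I(U,U')\le\delta\lambda|I|,\tag{C}$$

for a constant $C_1\ge1$ chosen below. All three hold for singletons. Assume them for the proper subintervals of $I_0$.

Let $A$ have at least two points and node $I\subset I_0$. Let $A_1,A_2$ be its parts in the halves $I_1,I_2$ of $I$. The *type* of $A$ lists the cells $U_1,U_2$ of $I_1$ containing $\min A_1,\max A_1$ and the cells $U_3,U_4$ of $I_2$ containing $\min A_2,\max A_2$. It determines the set $G$ of the middle pair $(\max A_1,\min A_2)$.

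That pair has $\tau\ge\sqrt{r^+(A_1)r^-(A_2)}$, where the distances are measured in the halves. Hence

$$\rho_I(A)(|I|/\tau)^{3/2}\le8\rho_{I_1}(A_1)\rho_{I_2}(A_2).$$

By (2.7) and the conditional independence of the halves,

$$\mathbf E_I\sum_{A\text{ of a given type}}\rho_I(A)\phi(A)\le\frac C{|I|}\big(\kappa_G(w_G)+e_I\big)\,h_{I_1}(U_1,U_2)\,h_{I_2}(U_3,U_4).\tag{2.8}$$

*Step 3: proof of (C) and (B).* Suppose $I$ is the $i$th of the $B=2^d$ intervals $d$ generations below $I_0$. Then

$$\rho_{I_0}(A)\le\pi_i\,\rho_I(A),\qquad\pi_i=\Big(\frac{B^2}{i(B+1-i)}\Big)^{3/4},\qquad\sum_i\pi_i\le CB.$$

Under $\mathbf E_{I_0}$, the variable $w_G$ contains $2d$ independent uniform noise terms. Hence $\mathbf E_{I_0}\kappa_G(w_G)\le C/(a\sqrt{d+1})$.

Insert this in (2.8), multiply by $\pi_i$, and sum over types and over nodes with $d<2L$. By (B) and (2.5), these deterministic bounds add up to at most

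$$CC_1^2\,\ell^{-1/2}\lambda|I_0|.\tag{2.9}$$

A set meeting two cells of $I_0$ has $d<L$, and its type determines its first and last cells in $I_0$. This proves (C).

For (B), it remains to consider sets within one cell of $I_0$. If the $i$th cell is a singleton, or is not at an end of $I_0$, then $\rho_{I_0}\le C\pi_i$ on its subsets. By (A), these cells contribute at most $C_0\lambda|I_0|$, with $C_0$ independent of $C_1$. End cells that are not singletons contribute at most $2\cdot2^{-L/4}C_1\lambda|I_0|$, by (B). So we may take $C_1=C_0+1$.

*Step 4: proof of (A).* Singletons contribute $\lambda|I_0|$. Nodes with $d<2L$ contribute $o(\lambda|I_0|)$, by (2.9).

Let $I$ have $d\ge2L$ and lie in the cell $U_0$ of $I_0$. Then $\omega_I$ is reached from $\omega_{U_0}$ in $i\ge1$ steps, and each $i$ arises from at most $L$ values of $d$. Write $\psi_i=\psi_i(\omega_{U_0})$ and $\psi_i'=\psi_i(\omega'_{U_0})$. By Cauchy–Schwarz, the measure

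$$\mathbf E_{I_0}\big[g(\omega_I)g(\omega_I');\ \bar V-\bar V'\in\cdot\,\big]\quad\text{has density at most }\psi_i\psi_i'.\tag{2.10}$$

This remains true if we also condition on all the noise. In particular, $\mathbf E_{I_0}\kappa_G(w_G)\le C\psi_i\psi_i'/\lambda^2$. By (2.8), (B) and (C), the types with $U_1\ne U_2$, with $U_3\ne U_4$, or with an irregular middle pair contribute at most

$$C(\delta\psi_i\psi'_i+\lambda^2e_I)|I|.$$

Every other set with node $I$ has $A_1\subset U$ and $A_2\subset U'$, for cells $U,U'$ of $I$ that give regular pairs. Apply (2.6), then (A) in $U$ and $U'$, and then (2.10). The contribution of these two cells is at most

$$|U||U'|\Big(\frac{(1+2\delta)\psi_i\psi_i'}{|G|}+\frac{C\lambda^2}{|I|}\Big).$$

For regular pairs the cells have length $o(|G|)$, so

$$\sum_{U,U'}\frac{|U||U'|}{|G|}\le(1+o(1))\int_0^{|I|/2}\!\!\int_0^{|I|/2}\frac{dx\,dy}{x+y}=(1+o(1))|I|\log2.$$

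Summing over nodes and using (2.5), we obtain

$$\mathbf E_{I_0}\sum_A\phi(A)\le(1+o(1))\sum_{U_0}|U_0|\big(\lambda+\Psi(\omega_{U_0})\Psi(\omega'_{U_0})\big).$$

By Cauchy–Schwarz, each bracket is at most $(1-\eta/2)\sqrt{g_1(\omega_{I_0})g_1(\omega'_{I_0})}$. The error terms are uniform in $I_0$, so (A) follows and the induction is complete.

The first assertion of the lemma follows from (B). For the second, averaging over $v'$ gives $\mathbf E\kappa_G(w_G)\le C$. We then sum (2.8) over all types and nodes, using (2.5). □

#### 2.2.3. Proof of Proposition 2.2

Put $f(0)=0$ and $f(1)=1/2$. On the intervals $I_j=[2^j,2^{j+1})$, for $0\le j\le\log_2m$, use independent cascades with base slopes

$$v_j=\tfrac12+s_j\chi_{\lfloor j/L\rfloor}+\eta\zeta_j,\qquad s_j=\tfrac12-13\eta-\beta j\log2.$$

Here the $\chi_i$ and $\zeta_j$ are independent and uniform on $[-1,1]$. The numbers $s_j$ are bounded away from $0$.

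The noise in a slope is a sum of at most $2n$ terms. By Hoeffding's inequality, the excess of its absolute value over $4\eta$ has mean at most $Ce^{-4H}$. If $H=n$, the sum is at most $2\eta$ in absolute value. Together with Lemma 2.3(i), this proves (a).

Let $t\in I_j$. Using $\zeta'_{j-1}$ as a pivot when $j\ge1$, we see that a collision at $t$ has probability at most $C2^{-j}$. If $j=iL+k$ with $1\le k<L$, the coefficient of $\chi'_i$ in $f'(t)$ is at least $s_jt(1-2^{-k})$. The probability is then at most $1/(2s_jt(1-2^{-k}))$. Thus

$$\mathbf EN\le\sum_j\frac{\log2}{2s_j}+O(n/L),$$

which gives the first bound in (b).

Let $P(A)$ be the probability that every time in $A$ is a collision, so that $\mathbf Ee^{\mu^2N}=1+\sum_A\lambda^{|A|}P(A)$. For $A\subset[1,m)$, put $A_j=A\cap I_j$. Within each $A_j$ we use the pivots already chosen.

For the first point of $A_j$ there are two cases. If $A_{j-1}$ is empty, we use $\zeta'_{j-1}$, at cost $C2^{-j}$; for $j=0$ no pivot is needed. Otherwise we use the noise of a largest dyadic interval between that point and the preceding one. If their distance is $\tau$, the cost is

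$$\frac2{a\tau}\le\frac C{a2^j}\Big(\frac{2^{j-1}}{r^+(A_{j-1})}\cdot\frac{2^j}{r^-(A_j)}\Big)^{3/4}.$$

These extra pivots affect no $\phi(A_i)$ and no earlier collision in $A$. Therefore

$$\lambda^{|A|}P(A)\le\mathbf E\prod_{j:A_j\ne\emptyset}C\,a^{-1\{A_{j-1}\ne\emptyset\}}\,2^{-j}\rho_{I_j}(A_j)\phi(A_j).$$

The factor $\rho$ can be omitted when only one $A_j$ is nonempty.

Given the base slopes, the cascades are independent. By the first part of Lemma 2.4, the sets meeting at least two of the $I_j$ contribute at most

$$C\lambda n\sum_{k\ge1}(C\lambda n+C\lambda/a)^k=o(\lambda n).$$

By the second part, the sets of two or more points within a single $I_j$ contribute $o(\lambda n)$ in total. Sets containing $0$ and another time contribute $O(\lambda^2n)$. Since $(\lambda-\mu^2)\mathbf EN=O(\lambda^2n)$, this proves (b). □

## 3. The minimax risk

Here and in Section 4, we apply the propositions without deletions, so that $H=n$.

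### 3.1. Short paths

By passing to subsequences, we may assume that $c_m\to c\in[0,1)$. Then

$$\sigma_m^2\sim\mu^2n\int_0^1\frac{dx}{1-cx},\qquad\sigma_m\to0.$$

#### 3.1.1. Proof of Theorem 1.1: upper bound on the risk

Suppose $c>0$. For $1\le t<m$, let

$$R_t=\{0\le z\le t:\ \min(z,t-z)>t(\beta_-\log t-\eta)\}.$$

These sets are nonempty. A path with no exposed interval has $S_t\in R_t$ for all $t$. The statistic

$$\sum_t\frac1{|R_t|}\sum_{z\in R_t}X_{t,z}$$

is $N(0,\Lambda)$ under $H_0$ and $N(\mu\Lambda,\Lambda)$ under every such path, where

$$\Lambda=\sum_t\frac1{|R_t|}\ge(1-o(1))\,n\int_0^1\frac{dx}{1+2\eta-(1-\eta)cx}.$$

Reject if this statistic is significant at level $\alpha-1/m$, or if the test of Proposition 2.1 rejects. The level is at most $\alpha$. Since $\mu\sqrt\Lambda\gg1/m$, the power against every path is at least $\alpha+(1-o(1))\varphi(z_\alpha)\mu\sqrt\Lambda$. Now let $\eta\to0$.

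If $c=0$, use the linear statistic alone, at level $\alpha$, with $R_t=\{0,\dots,t\}$. In both cases, $\alpha=1/2$ gives the bound on $\gamma_m$.

#### 3.1.2. Proof of Theorem 1.1: lower bound on the risk

Suppose $c>0$, and take $S=\lfloor f\rfloor$ from Proposition 2.2. This is a path, by (a). Let $\mathcal L$ be the likelihood ratio of the mixture, and put

$$\mathcal L_1=\mu\sum_x\mathbf P(x\in S)X_x.$$

We have $\mathbf E_0\mathcal L^2=\mathbf Ee^{\mu^2N}$ and $\mathbf E_0\mathcal L\mathcal L_1=\mathbf E_0\mathcal L_1^2=\mu^2\mathbf EN$. Hence

$$\mathbf E_0(\mathcal L-1-\mathcal L_1)^2=\mathbf E(e^{\mu^2N}-1-\mu^2N)=o(\mu^2n).$$

Since $\mathcal L_1$ is normal, any test $T$ of size $\alpha$ has average power

$$\mathbf E_0T\mathcal L\le\alpha+\varphi(z_\alpha)\mu\sqrt{\mathbf EN}+o(\mu\sqrt n),$$

uniformly in $T$ and $\alpha$. Insert the bound on $\mathbf EN$ and let $\eta\to0$. The statement about $\gamma_m$ follows because $\varphi\le1/\sqrt{2\pi}$.

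If $c=0$, use the prior built for the larger mean $\bar\mu$ with $c(m,\bar\mu)=\eta$. As $(e^x-1-x)/x$ is increasing, the remainder is still $o(\mu^2n)$, and the same argument applies. □

### 3.2. Long paths

#### 3.2.1. Proof of Theorem 1.2: upper bound

Let $m_1=\lceil m_c^{1+\delta/2}\rceil$ and $M=\lfloor m/m_1\rfloor$. Apply Proposition 2.1, with $m_1$ in place of $m$, to each box

$$Q_{k,i}=[km_1,(k+1)m_1)\times[im_1,(i+2)m_1),\qquad0\le k<M.$$

Flag a box if its test rejects. Here $c=1+\delta/2$, and we choose $\eta$ with $(1-\eta)c/2-\eta>1/2$. Then any path that stays in a box throughout its time range has an exposed interval there.

A *coarse path* is a sequence $(i_k)$ with $i_0=0$ and increments in $\{0,1\}$. A path $S$ stays in the boxes of the coarse path $i_k=\lfloor S_{km_1}/m_1\rfloor$. Reject if some coarse path has at least $M/2$ flagged boxes.

Flags with different $k$ are independent. So the risk is at most $2\cdot4^Mm_1^{-M/2}\le e^{-M}$, and $M\ge m/m_c^{1+\delta}$ for small $\mu$.

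#### 3.2.2. Proof of Theorem 1.2: lower bound

Let $m_0\to\infty$ with $\limsup c(m_0,\mu)<1$. Apply Proposition 2.2 at length $m_0$, with a larger mean if necessary. Concatenate the increments of independent copies to obtain $f$ on $[0,m]$.

Let $u$ be deterministic, with $u(0)=0$ and increments in $[-\eta,\eta]$. Then $S=\lfloor f+u\rfloor$ is a path. We claim that the likelihood ratio of this mixture satisfies

$$\log\mathbf E_0\mathcal L^2=o(\lceil m/m_0\rceil),\qquad\text{uniformly in }u.\tag{3.1}$$

Condition on the past of two copies at the start of a block, where they have heights $x$ and $x'$. Let $\mathcal L_x$ be the likelihood ratio for that block when started from $x$. The conditional expectation of the block's factor in $e^{\mu^2N}$ is $\mathbf E_0\mathcal L_x\mathcal L_{x'}$. This is at most $\sup_x\mathbf E_0\mathcal L_x^2$, which is $1+o(1)$ by Proposition 2.2(b). Multiplying over the blocks proves (3.1).

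By Cauchy–Schwarz,

$$1\le\mathbf E_0\min(\mathcal L,1)\cdot\mathbf E_0[\mathcal L\max(\mathcal L,1)].$$

So the Bayes risk $\mathbf E_0\min(\mathcal L,1)$ is at least $1/(2\mathbf E_0\mathcal L^2)$. Take $u=0$ and $m_0=\lceil m_c^{1-\delta}\rceil$. □

## 4. Extension to estimation

### 4.1. Proof of Theorem 1.3: upper bound

Clearly $\mathcal R_m\le m$. For $m\ge m_1$, we use the flags of Section 3.2.1. Fix $k<M$, and consider the coarse paths up to index $k$. The *lag* of such a path is the largest $r$ for which fewer than $r/2$ of its last $r$ boxes are flagged, or $0$ if there is no such $r$. Let $\hat i_k$ be the endpoint of a coarse path of least lag.

The true coarse path has lag at least $r$ with probability at most $2(4/m_1)^{r/2}$. Suppose its lag is less than $r$ and $|\hat i_k-i_k|=r+1\ge2$. Then the last $r$ boxes of the chosen path contain no signal, yet at least half of them are flagged. There are at most $2^r$ possible sequences of these boxes, so this has probability at most $(16/m_1)^{r/2}$.

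It follows that $\mathbf E_S|\hat i_k-i_k|\le2$ for small $\mu$. Put $\hat S_t=m_1\hat i_k$, where $k=\min(\lfloor t/m_1\rfloor,M-1)$. Then $\mathcal R_m\le Cm_1$, and $\delta$ is arbitrary.

### 4.2. Proof of Theorem 1.3: lower bound

Take $m_0=\lceil\min(m,m_c)^{1-\delta}\rceil$ in Section 3.2.2. Let $B=Rm_0$ for a large fixed integer $R$, and let $M=\lfloor m/(2B)\rfloor$. Draw independent uniform signs $b_1,\dots,b_M$. Give $u$ slope $\eta b_i$ on the $i$th segment of length $2B$, and slope $0$ after the last segment. By (3.1), the mutual information satisfies

$$I(b;X)\le\max_b\mathrm{KL}(\mathbf P_b\,\|\,\mathbf P_0)\le\max_b\log\mathbf E_0\mathcal L_b^2=o(M).$$

Let $t$ be in the first half of segment $i$. The variable $S_{t+B}-S_t-B/2-\eta b_iB$ has $L^2$ norm at most $m_0\sqrt{R+1}+1$. For large $R$, it is smaller than $\eta B/2$ in absolute value with probability at least $7/8$.

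Suppose an estimator has worst-case average error at most $\eta B/100$. Pick $t$ uniformly in the first half of segment $i$, and estimate $b_i$ by the sign of $\hat S_{t+B}-\hat S_t-B/2$. By Markov's inequality, the error probability averaged over $i$ is at most $1/4$. Fano's inequality then gives $I(b;X)\ge M/10$, a contradiction. So $\mathcal R_m\ge\eta m_0/100$, and $\delta$ is arbitrary. □

## 5. Extension to paths with gaps

By monotonicity in $\mu$, we may assume that $\frac89\mu^2n\ell\to c$, with $1<c<\infty$ or $0<c<1$.

### 5.1. Proof of Theorem 1.4: upper bound

For $c>1$, choose $\eta$ with $(1-\eta)c/2-\eta>1/2$. Then $[0,m-1)$ is exposed for every $\varepsilon$-trail, and Proposition 2.1 applies.

### 5.2. Proof of Theorem 1.4: lower bound

For $c<1$, take $f$ from Proposition 2.2. Call a time $t<m$ *bad* if $\sum_{t'\le s<t}x_s>\eta(t-t')$ for some $0\le t'<t$. By the Hardy–Littlewood maximal inequality, there are at most $C\sum_sx_s$ bad times. By (a), there are fewer than $\varepsilon m$ of them with probability $1-O(\varepsilon)$.

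If $t$ is not bad, then $0\le f(t)-f(t')\le t-t'$ for all $t'<t$. So the points $(t,\lfloor f(t)\rfloor)$ at the times that are not bad lie on a path from the origin. Raise the mean at these points only.

Two independent copies of this set share at most $N$ points. Hence $\mathbf E_0\mathcal L^2\le1+O(\mu^2n)\to1$, and the mixture approaches $\mathbf P_0$ in total variation. Conditioning the set to be an $\varepsilon$-trail changes the mixture by $O(\varepsilon)$. The minimax risk therefore tends to $1$. □

## 6. Discussion

### 6.1. The critical window

We have not determined the risk when $c(m,\mu)\to1$. Theorem 1.1 suggests that it stays away from $0$ and $1$ at a relative distance $(\log m)^{-\theta}$ below the exact critical mean, for $0<\theta<1$. A heuristic analogy with the log-normal limits of [7] suggests that the limit there is $2\mathbf P(N(0,1)>\sigma/2)$, with $\sigma^2=\frac98\log\frac1{1-\theta}$. This is only a conjecture, and our estimates locate the critical mean only to first order.

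### 6.2. Unknown starting location

Proposition 2.1 makes no use of the origin. So Theorem 1.4 holds unchanged when the path may start at any of $O(m)$ consecutive vertices, as in [8]. The test in Section 3.1.1 does use the origin, and we do not know the analogue of Theorem 1.1 in that setting.

## Appendix: Proof of Lemma 2.3

*Construction.* Put

$$b=\beta L\log2,\quad k_0=\lceil n/(LH)\rceil,\quad\langle k\rangle=k_0+k,\quad\theta=\ell^{-1/2},\quad r=\lceil\ell\rceil.$$

Then $bk_*\le1$ and $\log(\langle k_*\rangle/k_0)\le\ell+2$. Fix an integer $R\ge e^{2/\eta}$, and let $R_0=0$ and $R_l=R^l$ for $l\ge1$.

Let $y$ have density $p$. The laws of $j(y-1)$, for $j\ge0$, increase in the convex order. By Strassen's theorem [17], any such sequence is the sequence of marginals of a Markov martingale. Construct $\tilde M$ by running an independent copy of this martingale on each *stage* $[R_{l-1},R_l]$ and adding up the increments. Put

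$$M_k=r\tilde M_{\lfloor\min(k,\eta k_*)/r\rfloor},\qquad\text{so that}\quad-k\le M_k\le2\eta k_*.$$

Independently, let $Z_0=0$, and let the increments $Z_k-Z_{k-1}$ be independent and uniform on $[-\theta\langle k\rangle^{1/2},\theta\langle k\rangle^{1/2}]$.

The chain runs in *epochs*, each with fresh copies of $M$ and $Z$. The first starts at value $0$. An epoch started at value $v$ has, at age $k$, the value

$$V=v+b(\pm M_k+Z_k),$$

with the plus sign if $v\le0$ and the minus sign otherwise. It ends as soon as $|Z_k|>\eta\langle k\rangle$, and a new epoch of age $0$ then starts at the current value. The state records the total time, the starting value and the history of the current epoch. The value $V$ is a martingale.

Let $q(\omega)$ be the probability that the current epoch ends within the lifetime of the chain. Apply Hoeffding's maximal inequality on each of the $O(\ell)$ dyadic ranges of $\langle k\rangle$. This gives

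$$q(\omega)\le C\ell e^{-\eta^2\ell/128}=o(1)\qquad\text{if }|Z_k|\le\tfrac34\eta\langle k\rangle\text{ in the state }\omega.\tag{A.1}$$

*Proof of (i).* At every age $k\ge1$, including the last one of an epoch,

$$|Z_k|\le2\eta\langle k\rangle\le4\eta k+2\eta n/(LH).$$

The choice of sign gives $|V|\le\max(|v|,2\eta bk_*)+bk+b|Z_k|$. If $\nu$ epochs make at least one step, it follows that

$$|V(\omega_i)|\le bi+6\eta+\eta\nu/H.$$

We always have $\nu\le k_*\le n$. This gives $|V|\le n$ and settles the case $H=n$. In general, (A.1) gives $\mathbf P(\nu>j)\le o(1)^j$, so $\mathbf E(\nu-H)_+\le e^{-2H}$.

*Proof of (ii).* Define the decreasing function

$$\Gamma(k)=\lambda\Big(1-\eta-(1-2\eta)\frac{\log(\langle k_*\rangle/\langle k\rangle)}{\ell+2}\Big)^{-1},\qquad0\le k\le k_*.$$

It satisfies $\lambda\le\Gamma\le\lambda/\eta$ and

$$\int_k^{k_*}\Gamma(x)^2\frac{dx}{\langle x\rangle}=\frac{\lambda(\ell+2)}{1-2\eta}\Big(\Gamma(k)-\frac\lambda{1-\eta}\Big).\tag{A.2}$$

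Call a state of age $k$ *calm* if $|Z_k|\le\eta\langle k\rangle/2$. Put $g=\Gamma(k)$ on calm states and $g=5\lambda/\eta$ on the others.

Define $\psi^0_i$ and $\Psi_0$ like $\psi_i$ and $\Psi$, but restricted to the event that the current epoch has not ended before step $i$. Let $\Psi_*$ be the supremum of $\Psi$ over states of age $0$. It is finite, because a single step of $Z$ has bounded density. The Markov property and Minkowski's inequality give

$$\Psi(\omega)\le\Psi_0(\omega)+q(\omega)\Psi_*.\tag{A.3}$$

Let $\omega$ have age $k'$, and write $k=k'+i$. We bound $\psi_i^0$ in two ways.

First, split according to whether the epoch ends at step $i$. In each case the blend has the form $v+b(\pm M_k+Z_k)+F$, where $(M_k,F)$ can be taken independent of $(Z_j)_{j\le k}$. For a new epoch this uses $M_1=0$. The variable $Z_k-Z_{k'}$ is log-concave with variance at least $\theta^2i\langle k\rangle/6$, so its density is at most $C/(\theta\sqrt{i\langle k\rangle})$. Therefore

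$$(\psi_i^0)^2\le\frac{C\lambda^2}{b\theta\sqrt{i\langle k\rangle}}.$$

We use this bound when $k\le2rR^2\langle k'\rangle$, when $k>\eta k_*$, and when $r$ divides $k+1$. Over these $k$, the sum of $(i\langle k\rangle)^{-1/2}$ is $O(\log\ell)$. Their contribution to $\Psi_0^2$ is thus at most $C\lambda^2\log\ell/(\beta\theta)=o(\lambda)$.

For every other $k$, the next step of $M$ is zero. So the weight, the restriction and $F$ are all independent of $M$. Let $j=\lfloor k/r\rfloor\in(R_{l-1},R_l]$. Then $l\ge3$, and stages $l-1$ and $l$ both start after age $k'$. Each supplies an independent summand of $M_k$ whose law is a rescaling of $p$.

Convolution does not increase the $L^2$ norm. So the density of $bM_k$ has squared norm at most $4/(9brd_j)$, where $d_j=\max(j-R_{l-1},R_{l-1}/2)$. Also, $|Z_k|\le\eta\langle k\rangle/2$ with probability $1-o(1)$, by Hoeffding's inequality. Hence

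$$(\psi_i^0)^2\le(1+o(1))\frac{4\,\Gamma(k)^2}{9brd_j}.$$

Each $j$ arises from at most $r$ values of $k$. Over one stage, $\sum_j1/d_j\le2+\log R\le(1+\eta)\log R$. Over the corresponding ages, $\Gamma$ varies by a factor $1+o(1)$ and $\int dx/\langle x\rangle=(1+o(1))\log R$. Incomplete first and last stages contribute $O(\lambda^2/\beta)=o(\lambda)$. By (A.2) and the inequality $1+\eta\le(1-\eta)(1+6\eta)(1-2\eta)$,

$$\Psi_0(\omega)^2\le(1+\eta)\frac4{9\beta}\int_{k'}^{k_*}\Gamma(x)^2\frac{dx}{\langle x\rangle}+o(\lambda)\le(1-\eta)\Gamma(k')-\lambda+o(\lambda).\tag{A.4}$$

Applied at age $0$, the bounds (A.1), (A.3) and (A.4) give $\Psi_*^2\le\lambda/\eta$. Every state then satisfies $\lambda+\Psi^2\le\lambda+4\lambda/\eta$. This proves (ii) when $\omega$ is not calm.

If $\omega$ is calm and has age $k$, any state $\tilde\omega$ within two steps is in the same epoch and satisfies the condition in (A.1). Since $\Gamma$ is decreasing, (A.3) and (A.4) give

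$$\lambda+\Psi(\tilde\omega)^2\le(1-\eta+o(1))\Gamma(k)\le(1-\eta/2)g(\omega).\qquad\square$$

## References

[1] Arias-Castro, E., Candès, E. J. and Durand, A. (2011). Detection of an anomalous cluster in a network. *Ann. Statist.* **39** 278–304.

[2] Arias-Castro, E., Candès, E. J., Helgason, H. and Zeitouni, O. (2008). Searching for a trail of evidence in a maze. *Ann. Statist.* **36** 1726–1757.

[3] Benjamini, I., Pemantle, R. and Peres, Y. (1998). Unpredictable paths and percolation. *Ann. Probab.* **26** 1198–1211.

[4] Berger, N. and Peres, Y. (2012). Detecting the trail of a random walker in a random scenery. arXiv:1210.0314.

[5] Berger, Q. and Lacoin, H. (2017). The high-temperature behavior for the directed polymer in dimension 1+2. *Ann. Inst. Henri Poincaré Probab. Stat.* **53** 430–450.

[6] Blakley, G. R. and Roy, P. (1965). A Hölder type inequality for symmetric matrices with nonnegative entries. *Proc. Amer. Math. Soc.* **16** 1244–1245.

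[7] Caravenna, F., Sun, R. and Zygouras, N. (2017). Universality in marginally relevant disordered systems. *Ann. Appl. Probab.* **27** 3050–3112.

[8] Chatterjee, S. and Zeitouni, O. (2018). Thresholds for detecting an anomalous path from noisy environments. *Ann. Appl. Probab.* **28** 2635–2663.

[9] Goswami, S. and Mukherjee, R. (2026). Sharp minimax risks and phase transitions in sparse submatrix detection. arXiv:2605.31583.

[10] Häggström, O. and Mossel, E. (1998). Nearest-neighbor walks with low predictability profile and percolation in $2+\epsilon$ dimensions. *Ann. Probab.* **26** 1212–1231.

[11] Hoffman, C. (1998). Unpredictable nearest neighbor processes. *Ann. Probab.* **26** 1781–1787.

[12] Janson, S. (1997). *Gaussian Hilbert Spaces*. Cambridge Univ. Press.

[13] Johnson, W. B., Schechtman, G. and Zinn, J. (1985). Best constants in moment inequalities for linear combinations of independent and exchangeable random variables. *Ann. Probab.* **13** 234–253.

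[14] Kim, S. W. P. and Lamacraft, A. (2024). The planted directed polymer: inferring a random walk from noisy images. arXiv:2404.07263.

[15] Korsky, S. (2026). North-east lattice paths with few collinear vertices. arXiv:2607.02832.

[16] Lacoin, H. (2010). New bounds for the free energy of directed polymers in dimension 1+1 and 1+2. *Comm. Math. Phys.* **294** 471–503.

[17] Strassen, V. (1965). The existence of probability measures with given marginals. *Ann. Math. Statist.* **36** 423–439.
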